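\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Hol}{\text{-H\"ol}}

\begin{document}

\title{An exact Fernique theorem and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient form of the generalized Fernique theorem of Friz and Oberhauser. For any measurable functional on an abstract Wiener space, the largest median under adapted Cameron--Martin shifts of size $r$ equals the quantile of order $\Phi(r)$. This identifies the critical exponent of Gaussian integrability and decides what happens at that exponent. As our main application we remove complementary Young regularity from the tail estimate of Cass, Litterer and Lyons and find the exact constant in it, for every Gaussian rough path with covariance of finite $\rho$-variation, $\rho<2$. The Jacobian of a differential equation driven by such a path therefore has moments of all orders.
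\end{abstract}

\section{An Exact Fernique Theorem}

Fix an abstract Wiener space $(E,H,\mu)$. Write $\sigma$ for the norm of the embedding $H\subset E$ and $\Phi$ for the standard normal distribution function. In its sharp form, Fernique's theorem says that $\exp(\eta|x|^2)$ is $\mu$-integrable for $\eta<1/(2\sigma^2)$. Friz and Oberhauser \cite{FO} replaced the norm by any measurable, a.e.\ finite $f$ such that, for all $x$ outside a single null set,
\begin{equation}\label{FO}
|f(x)|\le c\,\big(|f(x-h)|+\sigma|h|_H\big)\quad\text{for all }h\in H,
\end{equation}
and proved that $\exp(\eta f^2)$ is integrable for $\eta<1/(2c^2\sigma^2)$. Later versions allow a second function on the right of (\ref{FO}) (see \cite{DOR} and \cite[Theorem 11.7]{FH}) or derive transportation-cost inequalities from similar hypotheses \cite{GJ}.

A bound such as (\ref{FO}), which holds for all $h$ at once, is not necessary. On $E=\R$ the function $(\log^+(1/|x|))^{1/2}$ has a Gauss tail without being locally bounded. A bound in probability for each fixed $h$ is not sufficient: the median of $1/|x+h|$ is largest at $h=0$, yet $1/|x|$ is not integrable. We show that the exact condition is a bound in probability for each \emph{adapted} shift.

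Let $(W_t)_{t\in[0,1]}$ be the $E$-valued Wiener process with $W_1\sim\mu$, in its natural filtration. Let $\U_r$ be the set of processes $u_t=\int_0^t\dot u_s\,ds$, where $\dot u$ is $H$-valued and progressively measurable and
\[
\int_0^1|\dot u_t|_H^2\,dt\le r^2\quad\text{a.s.}
\]
Then $|u_1|_H\le r$, and $\U_r$ contains the paths $t\mapsto th$ with $|h|_H\le r$. Call $u$ \emph{simple} if $\dot u$ takes finitely many values and is constant in time on the intervals of a deterministic dissection. Our tool is an adapted form of Borell's isoperimetric inequality \cite{Bor}, in which equality holds for every set.

\begin{theorem}\label{ThIso}
Let $A\subset C([0,1],E)$ be a Borel set with $\Pb(W\in A)=\Phi(a)$, $a\in[-\infty,\infty]$. For every $r\ge0$,
\begin{equation}\label{iso}
\sup_{u\in\U_r}\Pb(W+u\in A)=\Phi(a+r).
\end{equation}
The supremum may be restricted to simple $u$.
\end{theorem}

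\begin{proof}
Assume $r>0$. Put $\psi(y)=\Phi(\Phi^{-1}(y)+r)$, a continuous increasing map of $[0,1]$ onto itself. Let $G$ be a standard normal variable independent of $W$. If $v$ is progressively measurable and $\int_0^1|v_t|_H^2dt\le1$, then
\[
Z(v)=\int_0^1\langle v_t,dW_t\rangle+\Big(1-\int_0^1|v_t|_H^2\,dt\Big)^{1/2}G
\]
is standard normal. Indeed, integrating out $G$ and using Novikov's criterion gives $\Ex e^{\lambda Z(v)}=e^{\lambda^2/2}$ for all real $\lambda$.

\emph{Upper bound.} Let $u\in\U_r$, $Z=Z(\dot u/r)$ and $\Pb(W+u\in A)=\Phi(a')$. The conditional expectation of $e^{-rZ-r^2/2}$ given $W$ is the Girsanov density under which $W+u$ is a Wiener process. Hence
\[
\Phi(a)=\Ex\big[1_A(W+u)e^{-rZ-r^2/2}\big]\ge\Ex\big[1_{\{Z>-a'\}}e^{-rZ-r^2/2}\big]=\Phi(a'-r),
\]
because $\{Z>-a'\}$ minimizes the integral among events of probability $\Phi(a')$. Thus $a'\le a+r$.

\emph{Lower bound.} Consider first $g(w)=\gamma(\langle\xi_1,w_{t_1}\rangle,\dots,\langle\xi_k,w_{t_k}\rangle)$, where $\xi_i\in E^*$ and $\gamma$ is smooth, has bounded derivatives and takes values in a compact subset of $(0,1)$. We construct $u\in\U_r$ with
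\begin{equation}\label{smooth}
\Ex\,\psi(g(W+u))\ge\psi(\Ex\, g(W)).
\end{equation}
Define $\phi_t:E\to\R^k$ by $\phi_tx=(1_{\{t\le t_i\}}\langle\xi_i,x\rangle)_{i\le k}$, and let $\phi_t^*:\R^k\to H$ be the adjoint of its restriction to $H$. Set
\[
F(t,z)=\Phi^{-1}\Big(\Ex\,\gamma\Big(z+\int_t^1\phi_s\,dW_s\Big)\Big),\qquad b(t,z)=\phi_t^*\nabla F(t,z).
\]
The spatial derivatives of $F$ are bounded. Away from the times $t_i$, the backward heat equation for $\Phi(F)$ reads
\[
\partial_tF+\tfrac12\operatorname{tr}(\phi_t\phi_t^*\nabla^2F)=\tfrac12F\,|b|_H^2 .
\]
Since $b$ is bounded and Lipschitz in $z$, the system
\[
dz_t=\phi_t(dW_t+rv_t\,dt),\qquad de_t=-\tfrac12e_t|b(t,z_t)|_H^2\,dt,\qquad v_t=e_t\,b(t,z_t),
\]
with $z_0=0$ and $e_0=1$, has a strong solution, and $0<e_t\le1$. We have $\int_0^1|v_t|_H^2dt=1-e_1^2$. So $u=r\int_0^\cdot v_t\,dt$ belongs to $\U_r$, and $g(W+u)=\Phi(F(1,z_1))$. By It\^o's formula,
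\[
d\big(e_tF(t,z_t)\big)=\langle v_t,dW_t\rangle+r|v_t|_H^2\,dt .
\]
Integrating and adding $re_1^2+e_1G$ to both sides gives
\[
e_1\big(F(1,z_1)+re_1+G\big)=F(0,0)+r+Z(v).
\]
The two sides are positive with the same probability, that is,
\[
\Ex\,\Phi\big(F(1,z_1)+re_1\big)=\Phi\big(F(0,0)+r\big).
\]
As $e_1\le1$, this proves (\ref{smooth}).

Next approximate $v$ in $L^2(dt\otimes\Pb)$ by adapted step processes with finitely many values. Multiply each by $1-\varepsilon$, and set it to zero from the first step on which its accumulated energy would exceed $1$. For fixed $\varepsilon$ the probability of such a truncation tends to zero. Thus $u$ is a limit in probability, uniformly in time, of simple elements of $\U_r$. Since $\psi\circ g$ is bounded and continuous, (\ref{smooth}) holds with the supremum over simple $u\in\U_r$ on the left.

Finally choose functions $g_j$ of the above form with $g_j(W)\to1_A(W)$ in probability. Then also $\psi(g_j(W))\to1_A(W)$ in probability. The upper bound, applied to the sets $\{|\psi\circ g_j-1_A|>\varepsilon\}$, shows that
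\[
\sup_{u\in\U_r}\Ex\big|\psi(g_j(W+u))-1_A(W+u)\big|\to0 .
\]
So the supremum of $\Pb(W+u\in A)$ over simple $u$ is at least $\lim_j\psi(\Ex\, g_j(W))=\Phi(a+r)$.
\end{proof}

For a measurable map $f:E\to[-\infty,\infty]$ define the largest shifted median and its growth rate by
\[
m_f(r)=\inf\Big\{t\ge0:\ \Pb\big(|f(W_1+u_1)|\le t\big)\ge\tfrac12\text{ for all }u\in\U_r\Big\},\qquad
\kappa_f=\limsup_{r\to\infty}\frac{m_f(r)}r .
\]
The following theorem makes no further assumption on $f$.

\begin{theorem}[Exact Fernique]\label{ThMain}
Let $f:E\to[-\infty,\infty]$ be measurable.
\begin{enumerate}
\item[(i)] For $r,t\ge0$ we have $\mu(|f|>t)\le1-\Phi(r)$ if and only if $t\ge m_f(r)$.
\item[(ii)] For every $\eta>0$,
\[
\int\exp(\eta f^2)\,d\mu<\infty\quad\Longleftrightarrow\quad\int_0^\infty\exp\Big(\eta\, m_f(r)^2-\frac{r^2}2\Big)dr<\infty .
\]
\item[(iii)] These integrals are finite for $\eta<1/(2\kappa_f^2)$ and infinite for $\eta>1/(2\kappa_f^2)$. In particular, $f$ has a Gauss tail if and only if $\kappa_f<\infty$.
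\end{enumerate}
Simple shifts suffice in the definition of $m_f$. The same statements hold for a measurable functional of the whole path $W$, with $f(W+u)$ in place of $f(W_1+u_1)$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{ThIso} to $A=\{w:|f(w_1)|>t\}$, or to $\{w:|f(w)|>t\}$ for a path functional. The supremum in (\ref{iso}) is at most $1/2$ exactly when $a\le-r$. Together with the right-continuity of $t\mapsto\mu(|f|>t)$, this gives (i).

Let $Q$ be the lower quantile function of $|f|$. Then $|f|$ has the law of $Q(\Phi(G))$. By (i), $Q(\Phi(r))=m_f(r)$ for $r\ge0$, while $Q(\Phi(r))\le m_f(0)$ for $r<0$. This proves (ii).

If $\eta\kappa_f^2<1/2$, the integral over $r$ converges. If $\eta\kappa_f^2>1/2$, there are $\varepsilon>0$ and $r_j\to\infty$ with $\eta\, m_f(r_j)^2\ge(1/2+\varepsilon)r_j^2$. Since $m_f$ is nondecreasing, the integral over $[r_j,r_j+1]$ then tends to infinity.
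\end{proof}

\begin{remark}
Under (\ref{FO}) we have $|f(W_1+u_1)|\le c(|f(W_1)|+\sigma r)$ a.s., so that $m_f(r)\le c(m_f(0)+\sigma r)$ and $\kappa_f\le c\sigma$. This is the theorem of \cite{FO}. For simple $u$ the variable $u_1$ has finitely many values, so the null set in (\ref{FO}) may even depend on $h$. Replacing $1/2$ by $\Phi(b)$ in the definition of $m_f$ only changes $m_f(r)$ into $m_f(r+b)$ for large $r$. This covers the version in \cite[Theorem 11.7]{FH}.
\end{remark}

\begin{remark}
Adapted shifts are familiar from the Bou\'e--Dupuis formula \cite{BD}, where the energy is penalized in mean. The closest result to (\ref{iso}) that we know is due to Criens, Hartmann and Kupper \cite{CHK}. For controls of bounded energy they obtain its analogue on the logarithmic scale, in the small noise limit and for regular sets. In discrete time, the inequality $\le$ in (\ref{iso}) is the fully adaptive composition theorem of Gaussian differential privacy \cite{ST,KTH}. Our proof of the converse draws on the stochastic approach to Gaussian isoperimetry in \cite{BM,El}. The equation for $F$ and an exponential discount factor also appear in \cite{vH}.
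\end{remark}

\section{Applications}

We work on $[0,1]$ and refer to \cite{FV,FH} for rough paths. The letters $I,J$ denote subintervals, $|J|$ is the length of $J$, and $x_J$ is the increment of a path over $J$. For a rough path with levels $\mathbf x^l$ we use Euclidean tensor norms and put
\[
\|\mathbf x_J\|=\max_l|\mathbf x_J^l|^{1/l},\qquad\|\mathbf x\|_{1/p\Hol}=\sup_J\frac{\|\mathbf x_J\|}{|J|^{1/p}} .
\]
There are two levels in Section \ref{SecBM} and three afterwards.

\subsection{Brownian motion and It\^o integrals on $\R^d$}\label{SecBM}

Adapted shifts can be handled by It\^o calculus, so the functional needs no pathwise regularity. We illustrate this with $E=H=\R^d$.

\begin{proposition}
Let $\theta_t(W)$ be a progressively measurable $d\times d$ matrix of operator norm at most $1$, and let $\mathbf M$ be the Stratonovich lift of $M=\int\theta(W)\,dW$. For $p>2$ there is $C=C(p,d)$ such that
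\[
\Pb\big(\|\mathbf M\|_{1/p\Hol}>C+r\big)\le1-\Phi(r),\qquad r\ge0 .
\]
In particular $\exp(\eta\|\mathbf M\|_{1/p\Hol}^2)$ is integrable for all $\eta<1/2$.
\end{proposition}

\begin{proof}
Let $u\in\U_r$. By Girsanov's theorem, $\mathbf M(W+u)$ is a.s.\ the Stratonovich lift of $\tilde M+h$, where $\tilde M=\int\theta(W+u)\,dW$ and $h=\int\theta(W+u)\,du$. Put $K=\|\tilde{\mathbf M}\|_{1/p\Hol}$. The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion \cite[Theorem 3.1]{FH} give $\Ex K\le C/2$, uniformly in $\theta$ and $u$. The total variation of $h$ on $J$ is at most $r|J|^{1/2}$. Hence the first level of the lift is bounded by $(K+r)|J|^{1/p}$. After an integration by parts in one of the mixed integrals, the second level is bounded by $(K^2+2Kr+r^2/2)|J|^{2/p}$. The shifted H\"older norm is therefore at most $K+r$, its median is at most $C+r$, and Theorem \ref{ThMain} applies.
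\end{proof}

The value $1/2$ is optimal for Brownian motion, where the norm dominates $|W_1|$. The constant stated in \cite{FO} for that case is $1/(1+\sqrt2)$.

\subsection{Gaussian processes on $\R^d$}\label{SecGauss}

Let $X$ be a continuous centered Gaussian process in $\R^d$ with $X_0=0$ and independent components, realized as the coordinate process on its abstract Wiener space $(E,H,\mu)$. Put $R_i(I\times I')=\Ex[X^i_IX^i_{I'}]$. For a rectangle $Q$, let $V_\rho(R_i;Q)$ be the supremum, over grid partitions of $Q$, of the $\ell^\rho$-norm of these increments. Our only assumption is
\[
\max_iV_\rho(R_i;[0,1]^2)<\infty\quad\text{for some }\rho\in[1,2).
\]
Then $X$ has a natural step-$3$ lift $\X$, of finite $p$-variation for all $p>2\rho$ \cite[Chapter 15]{FV}. Elements $h\in H$ have finite $\rho$-variation, and hence a step-$3$ lift $S(h)$ by Young integration.

For a nonnegative function $A$ of intervals, put $\|A\|_{p;J}=\sup(\sum_IA(I)^p)^{1/p}$, the supremum being over dissections of $J$. Define
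\begin{align*}
n_\delta(A)&=\text{the largest number of non-overlapping intervals $J$ with }A(J)>\delta,\\
N_{p,\delta}(A)&=\text{the largest number of non-overlapping intervals $J$ with }\|A\|_{p;J}\ge\delta .
\end{align*}
We identify a path $h$ with $J\mapsto|h_J|$ and a rough path $\mathbf x$ with $J\mapsto\|\mathbf x_J\|$. Up to an additive $1$ and the choice of homogeneous norm, $N_{p,a}(\X)$ is the number of greedy intervals introduced by Cass, Litterer and Lyons \cite{CLL}. By their theorem, in the form given in \cite{FR13}, $N_{p,a}(\X)^{1/q}$ has a Gauss tail under \emph{complementary Young regularity}, which means that $H\hookrightarrow C^{q\text{-var}}$ with $1/p+1/q>1$. An assumption of this kind is also made in \cite{FO}. It can always be met when $\rho<3/2$, and also under a stronger mixed variation condition on the covariance \cite{FGGR}, but it can fail for every $\rho\ge3/2$ (Remark \ref{RemEx}). We do without it and determine the constant.

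\begin{theorem}\label{ThCLL}
Let $2\rho<p<4$, $a>0$ and $1\le q\le\rho$. Set
\[
\Lambda(r)=\sup_{|h|_H\le r}N_{p,a}(S(h)),\qquad\kappa=\limsup_{r\to\infty}\frac{\Lambda(r)^{1/q}}{r}\in[0,\infty].
\]
Then $\Ex\exp\big(\eta N_{p,a}(\X)^{2/q}\big)$ is finite for $\eta<1/(2\kappa^2)$ and infinite for $\eta>1/(2\kappa^2)$. Moreover, $\kappa<\infty$ if and only if there is a constant $K$ with
\begin{equation}\label{weak}
n_\delta(h)\le K\,(|h|_H/\delta)^q\quad\text{for all }h\in H,\ \delta>0 .
\end{equation}
Condition (\ref{weak}) holds whenever $H\hookrightarrow C^{q\text{-var}}$. In particular it always holds for $q=\rho$.
\end{theorem}

To compute the shifted medians we show that a large shift of $\X$ is close to the lift of the shift itself on most intervals. Write $\Delta(\mathbf x,\mathbf y)$ for the interval function $J\mapsto\max_{l\le3}|\mathbf x^l_J-\mathbf y^l_J|^{1/l}$.

\begin{proposition}\label{PropShift}
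Assume (\ref{weak}) for some $q\in[1,\rho]$, and let $2\rho<p'<4$ and $\varepsilon>0$. For all sufficiently large $r$ and every $u\in\U_r$, the function $\Delta=\Delta(\X(W_1+u_1),S(u_1))$ satisfies, with probability at least $3/4$,
\begin{equation}\label{goal}
n_\delta(\Delta)\le\varepsilon\, r^q\,\delta^{-p'}\quad\text{for all }\delta\in(0,1].
\end{equation}
\end{proposition}

We use the following known facts. A 2D control is a continuous superadditive function of rectangles which vanishes on degenerate ones. The piecewise linear interpolation of $x$ along a dissection $D$ is denoted by $x^D$.
\begin{enumerate}
\item[(F1)] For $h\in H$ we have $\|h\|_{\rho;J}\le C_d|h|_H\max_iV_\rho(R_i;J^2)^{1/2}$. The covariances of $X^D$ have $\rho$-variation bounded uniformly in $D$, and $S(X^D)\to\X$ uniformly, in probability, as the mesh tends to zero \cite[Chapter 15]{FV}.
\item[(F2)] For $s>\rho$ there is a 2D control $\omega$ with $V_s(R_i;Q)^s\le\omega(Q)$ for all $i,Q$, and $\omega([0,1]^2)\le C_{\rho,s}\sum_iV_\rho(R_i;[0,1]^2)^s$ \cite[Theorem 1]{FVnote}.
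\item[(F3)] Suppose in addition that $s<2$ and $\omega(J^2)\le K_0|J|$ for all $J$, and let $p>2s$. Then $|\X^l_J|_{L^2}\le C|J|^{l/(2s)}$ and $\mu(\|\X\|_{1/p\Hol}>Ct)\le1-\Phi(t)$ for $t\ge1$, with $C=C(K_0,s,p,d)$ \cite[Theorem 15.33]{FV}.
\item[(F4)] For $s<2$ we have $\|S(h)\|_{s;J}\le C\|h\|_{s;J}$. For $p<4$ and continuous paths $x,h$ of bounded variation, $\|S(x+h)_J\|\le C(\|S(x)\|_{p;J}+\|h\|_{4/3;J})$ \cite[Chapter 9]{FV}.
\end{enumerate}
We also need three lemmas.

\begin{lemma}\label{LemCount}
Let $0<\gamma<p$. If $n_t(A)\le Kt^{-\gamma}$ for $0<t\le\delta$, then $N_{p,\delta}(A)\le\frac{2p}{p-\gamma}K\delta^{-\gamma}$.
\end{lemma}

\begin{proof}
An interval with $\|A\|_{p;J}\ge\delta$ has a dissection with $\sum_I\min(A(I),\delta)^p\ge\delta^p/2$. Summing over $k$ non-overlapping intervals of this kind gives
\[
k\,\delta^p/2\le\int_0^\delta p\,t^{p-1}n_t(A)\,dt\le\frac{p}{p-\gamma}K\delta^{p-\gamma},
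\]
as required.
\end{proof}

The second lemma is a standard iteration of the 2D Young inequality; compare \cite{FR14}.

\begin{lemma}\label{LemYoung}
Let $1\le s<2$ and $l\le3$. Let $A^1,\dots,A^l$ be independent continuous real processes, not necessarily centered, with square integrable total variation. Suppose that $|\Ex[A^k_IA^k_{I'}]|^s\le\omega_k(I\times I')$ for 2D controls $\omega_k$. Then the iterated integrals $Z_J=\int dA^1\cdots dA^l$ over $J$ satisfy
\[
|\Ex[Z_JZ_{J'}]|\le C_s\prod_{k=1}^l\omega_k(J\times J')^{1/s}.
\]
\end{lemma}

\begin{proof}
Let $t_0,t_0'$ be the left endpoints of $J,J'$, and put $\Gamma_k(t,t')=\Ex[(A^k_t-A^k_{t_0})(A^k_{t'}-A^k_{t_0'})]$. Define $F_1=\Gamma_1$ and $F_{k+1}(t,t')=\int_{[t_0,t]\times[t_0',t']}F_k\,d\Gamma_{k+1}$. By independence, $\Ex[Z_JZ_{J'}]$ is the value of $F_l$ at the upper right corner of $J\times J'$.

Each $F_k$ vanishes on the left and lower sides of $J\times J'$. For a rectangle $Q\subset J\times J'$, the values of $F_k$ at the corners of $Q$ and its $s$-variation along the sides of $Q$ are therefore at most $V_s(F_k;J\times J')$. The Young--Towghi inequality \cite{To} gives
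\[
\Big|\int_QF_k\,d\Gamma_{k+1}\Big|\le C_s\,V_s(F_k;J\times J')\,\omega_{k+1}(Q)^{1/s}.
\]
Summing $s$-th powers over a grid yields $V_s(F_{k+1};J\times J')\le C_sV_s(F_k;J\times J')\,\omega_{k+1}(J\times J')^{1/s}$, and the claim follows by induction.
\end{proof}

The third lemma converts second moments at fixed shifts into a bound for all shifts at once. It takes the place of Young integration between $X$ and $h$. The proof is the PAC-Bayesian smoothing argument of Catoni and Giulini \cite{CG}, which Aden-Ali \cite{AA} applied to Gaussian chaoses.

\begin{lemma}\label{LemPAC}
Let $Y_0,Y_1,Y_2$ be independent standard Gaussian vectors in a Euclidean space $V$, and let $\beta>0$. Let $\mathcal T$ be a nonempty finite family of maps $T:V^3\to\R$ which are linear in the first argument and affine in each of the others. Put $v_T(h)^2=\Ex[T(Y_0,h+\beta Y_1,h+\beta Y_2)^2]$. Then for all $x$ in a set of Gaussian measure at least $9/10$,
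\[
|T(x,h,h)|\le2v_T(h)\big(\log(15\,\#\mathcal T)+|h|^2/\beta^2\big)^{1/2}\quad\text{for all }h\in V,\ T\in\mathcal T .
\]
\end{lemma}

\begin{proof}
Write $T(x,y,z)=\tau_T(y,z)Z_T(x,y,z)$, where $\tau_T(y,z)$ is the norm of the linear form $T(\cdot,y,z)$ and $Z_T=0$ if this norm vanishes. Then $Z_T(Y_0,y,z)$ is standard normal or zero, so
\[
\Theta(x)=\sum_{T\in\mathcal T}\Ex\exp\big(Z_T(x,\beta Y_1,\beta Y_2)^2/4\big)
\]
has Gaussian mean at most $\sqrt2\,\#\mathcal T$. Hence $\Theta\le15\,\#\mathcal T$ on a set of measure at least $9/10$. The law of $\zeta=(h+\beta Y_1,h+\beta Y_2)$ has relative entropy $|h|^2/\beta^2$ with respect to that of $(\beta Y_1,\beta Y_2)$. By the entropy inequality,
\[
\tfrac14\Ex[Z_T(x,\zeta)^2]\le\log\Theta(x)+|h|^2/\beta^2 .
\]
Since $T(x,h,h)=\Ex[\tau_T(\zeta)Z_T(x,\zeta)]$ and $\Ex[\tau_T(\zeta)^2]=v_T(h)^2$, the Cauchy--Schwarz inequality gives the result.
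\end{proof}

\begin{proof}[Proof of Proposition \ref{PropShift}]
Choose $s$ and $p''$ with $2\rho<2s<p''<p'$, and put $\nu=1/(2s)>1/4$.

\emph{Step 1: reduction to finite dimension.} Fix a dissection $D$ and write
\[
x=W_1^D,\qquad h=u_1^D,\qquad\Delta=\Delta(S(x+h),S(h)).
\]
Let $L\ge1$. We shall show that for $r\ge r_0(L)$, with probability at least $3/4$,
\begin{equation}\label{goalD}
n_\delta(\Delta)\le C\,(r/L)^q\,\delta^{-p'}\quad\text{for all }\delta\in(0,1].
\end{equation}
Here and below $C$ is independent of $D,u,r,L,\delta$, and $r_0(L)$ is independent of $D,u,\delta$.

This suffices. Indeed, the law of $W_1+u_1$ is absolutely continuous with respect to $\mu$. By (F1) and continuity of Young integration, there is a sequence of dissections along which $S(x+h)\to\X(W_1+u_1)$ and $S(h)\to S(u_1)$ uniformly, almost surely. With probability at least $3/4$, (\ref{goalD}) holds for infinitely many of them. Since $n_\delta$ is lower semicontinuous under pointwise convergence, (\ref{goal}) follows on taking $L$ large.

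The vector $x$ is standard Gaussian in the finite-dimensional Cameron--Martin space $V$ of $X^D$, and $|h|_V\le r$. We claim that $n_\delta(h)\le2n_{\delta/3}(u_1)$. An interval with $|h_J|>\delta$ contains a piece with increment of norm greater than $\delta/3$ which is either a union of cells of $D$ or lies in one cell. There are at most $n_{\delta/3}(u_1)$ pieces of the first kind. If a cell contains $k$ pieces of the second kind, the increment of $u_1$ over it has norm greater than $k\delta/3$. By continuity, $u_1$ then has $k$ non-overlapping increments of norm greater than $\delta/3$ in that cell. This proves the claim. With (\ref{weak}) and Lemma \ref{LemCount} it gives, for each fixed $\gamma>q$,
\begin{equation}\label{hcount}
N_{\gamma,L\delta}(h)\le C\,(r/L)^q\,\delta^{-q}\quad\text{for all }\delta>0 .
\end{equation}

Let $\omega$ be the control that (F2) provides for $X^D$. Its total mass is bounded uniformly in $D$. All our counts are invariant under changes of time. Taking a multiple of $t+\omega([0,t]\times[0,1])$ as the new time, we may therefore assume that
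\begin{equation}\label{omega}
\omega(J\times[0,1])\le C|J|\quad\text{for all }J .
\end{equation}
In particular (F3) applies to $S(x)$.

\emph{Step 2: the case $q<4/3$.} By (F3), $\|S(x)\|_{p';[0,1]}\le C$ with probability at least $\Phi(1)>3/4$. On this event, by superadditivity and (\ref{hcount}), all but $C(L^2/\delta)^{p'}+C(r/L)^q\delta^{-q}$ members of any non-overlapping family satisfy
\[
\|S(x)\|_{p';J}\le\delta/L^2\quad\text{and}\quad\|h\|_{4/3;J}\le L\delta .
\]
For such $J$, (F4) shows that the polynomial $(\lambda,\lambda')\mapsto S(\lambda L^2x+\lambda'h/L)^l_J$ is bounded by $C\delta^l$ on $[-1,1]^2$. Its coefficients obey a bound of the same form. So the part of $S(x+h)^l_J$ of degree $j\ge1$ in $x$ is at most $CL^{l-3j}\delta^l\le C\delta^l$. Thus $\Delta(J)\le C\delta$, and (\ref{goalD}) follows for large $r$.

\emph{Step 3: the case $q\ge4/3$, passage to a grid.} Put
\[
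n=\lceil(r/L)^q\rceil,\qquad\beta=n^\nu,\qquad\text{so that}\quad r\le Ln^{3/4}.
\]
By (F3), the event $\|S(x)\|_{1/p''\Hol}>Cr$ has probability at most $\Phi(-2r)$. By Theorem \ref{ThIso}, with probability at least $\Phi(r)$,
\begin{equation}\label{ev1}
\|S(x+h)\|_{1/p''\Hol}\le Cr .
\end{equation}
The same bound holds for $S(h)$, by (F4), (\ref{omega}) and (F1) applied to $X^D$ with exponent $s$. On the event (\ref{ev1}) we thus have $n_\delta(\Delta)\le(Cr/\delta)^{p''}$. This is at most $\delta^{-p'}$ when $\delta\le\delta_*:=(Cr)^{-p''/(p'-p'')}$.

For larger $\delta$ we use \emph{grid intervals}, whose endpoints are multiples of $1/M$, where $M=\lceil r^k\rceil$. Let $J^\circ$ be the largest grid interval in $J$, with $\Delta(J^\circ)=0$ if there is none. Chen's relation and the two H\"older bounds give
\[
\Delta(J)\le\Delta(J^\circ)+CrM^{-1/(3p'')}\le\Delta(J^\circ)+\delta_*/2
\]
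for large $r$, once $k\ge2$ is fixed large enough in terms of $p'$ and $p''$. It therefore remains to prove the following, on an event of probability at least $4/5$:
\begin{quote}
$(*)$ For every $\delta\in(0,1]$, any family of non-overlapping grid intervals has at most $Cn\delta^{-2s}$ members with $\Delta(J)>C\delta$.
\end{quote}
Note that $\log M\le C\log n$ for $r\ge r_0(L)$.

\emph{Step 4: the event.} Let $w$ be a word of length $l\le3$. The coordinate $P(x)=S(x)^w_J$ is a polynomial of degree at most $3$ on $V$. By its Hermite expansion and (F3), $\Ex|\nabla P|_V^2\le3\,\Ex P^2\le C|J|^{2l\nu}$. By hypercontractivity, each of $|P|$ and $|\nabla P|_V$ exceeds $t|J|^{l\nu}$ with probability at most $C\exp(-t^{2/3}/C)$. There are at most $M^2$ grid intervals. So, with probability tending to one as $r\to\infty$, for all grid intervals and words,
\begin{equation}\label{ev2}
|S(x)^w_J|+|\nabla S(x)^w_J|_V\le(\log n)^2|J|^{l\nu}.
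\end{equation}

Next fix a word of length $l\in\{2,3\}$ and a position in it. Let $T_J(x,y,z)$ be the corresponding iterated integral over $J$, with $x$ in the chosen position and $y,z$ in the remaining ones. If $l=2$, it does not depend on $z$. Let $\mathcal T$ consist of all sums $\sum_{i=1}^n\pm T_{J_i}$, for all choices of word, position, signs and $n$ non-overlapping grid intervals. Then $\log\#\mathcal T\le Cn\log n$. Also $r^2/\beta^2\le L^2n$, because $\nu>1/4$. By Lemma \ref{LemPAC}, with probability at least $9/10$,
\begin{equation}\label{ev3}
|T(x,h,h)|\le CL\sqrt{n\log n}\;v_T(h)\quad\text{for all }T\in\mathcal T .
\end{equation}
The dependence of $h$ on $x$ does no harm, since the lemma is uniform in $h$. For large $r$, (\ref{ev2}) and (\ref{ev3}) hold together with probability at least $4/5$. Fix such an outcome.

\emph{Step 5: proof of $(*)$.} Take $\delta\in(0,1]$ and a family of non-overlapping grid intervals. Call a member $J$ \emph{good} if
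\[
|J|\le\delta^{2s}/n\quad\text{and}\quad\|h\|_{s;J}\le L\delta .
\]
By (\ref{hcount}), at most $Cn\delta^{-2s}$ members are not good. For good $J$, expand $S(x+h)^w_J-S(h)^w_J$ by multilinearity, and take $r\ge r_0(L)$.

By (\ref{ev2}), the term containing only $x$ is at most $(\log n)^2n^{-l\nu}\delta^l\le\delta^l$. When $l=3$, the terms containing $x$ twice add up to $\langle\nabla S(x)^w_J,h\rangle_V$. This is at most $Ln^{3/4-3\nu}(\log n)^2\delta^3\le\delta^3$. Every remaining term has the form $T_J(x,h,h)$.

Let $J_1,\dots,J_n$ be distinct good members and $T=\sum_i\pm T_{J_i}$. We estimate $v_T(h)$ by Lemma \ref{LemYoung}, applied to components of the independent processes $Y_0$, $h+\beta Y_1$ and $h+\beta Y_2$. The second moments of the first are controlled by $\omega$. Since $\beta^{2s}=n$, those of the other two are controlled by
\[
I\times I'\mapsto2\|h\|_{s;I}^s\|h\|_{s;I'}^s+2n\,\omega(I\times I'),
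\]
which is at most $C(L\delta)^{2s}$ on $J_i\times J_j$. By superadditivity and (\ref{omega}), $\sum_{i,j}\omega(J_i\times J_j)\le C\sum_i|J_i|\le C\delta^{2s}$. H\"older's inequality now yields
\[
v_T(h)^2\le C(L\delta)^{2l-2}\sum_{i,j=1}^n\omega(J_i\times J_j)^{1/s}\le CL^4\delta^{2l}n^{2-2/s}.
\]
Choosing the signs suitably in (\ref{ev3}) we obtain
\[
\sum_{i=1}^n|T_{J_i}(x,h,h)|\le CL^3n^{3/2-1/s}\sqrt{\log n}\;\delta^l\le n\delta^l,
\]
where the last step uses $s<2$. Thus, for each word and position, fewer than $n$ good members have $|T_J(x,h,h)|>\delta^l$. All but $Cn$ good members therefore satisfy $\Delta(J)\le C\delta$. This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThCLL}]
The last two assertions follow from $n_\delta(h)\le\|h\|_{q;[0,1]}^q\delta^{-q}$ and (F1). Observe also that (\ref{weak}) follows from the bound
\begin{equation}\label{weak2}
n_a(h)\le C(1+|h|_H)^q\quad\text{for all }h\in H.
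\end{equation}
Indeed, $n_a(h)\ge1$ forces $|h|_H\ge a/(2\sigma)$, so the $1$ can be dropped, and then we rescale $h$.

If $\kappa<\infty$, then (\ref{weak2}) holds because $n_a(h)\le\Lambda(|h|_H)$. Conversely, assume (\ref{weak}) and take $s\in(\rho,2)$. By (F4) and Lemma \ref{LemCount}, $N_{p,a}(S(h))\le N_{s,a/C}(h)\le C'|h|_H^q$, so $\kappa<\infty$.

Let $f=N_{p,a}(\X)^{1/q}$. By Theorem \ref{ThMain} it remains to show that $\kappa_f=\kappa$. Suppose first that $\kappa<\infty$. Fix $p'\in(2\rho,p)$, $0<\theta<\min(a,1)$ and $\varepsilon>0$. On the event (\ref{goal}), Lemma \ref{LemCount} gives $N_{p,\theta}(\Delta)\le C_\theta\varepsilon r^q$. By Minkowski's inequality, $\|\mathbf x\|_{p;J}$ and $\|\mathbf y\|_{p;J}$ differ by at most $\|\Delta(\mathbf x,\mathbf y)\|_{p;J}$. Hence for large $r$ and each $u\in\U_r$, with probability at least $3/4$,
\[
N_{p,a+\theta}(S(u_1))-C_\theta\varepsilon r^q\le f(W_1+u_1)^q\le N_{p,a-\theta}(S(u_1))+C_\theta\varepsilon r^q .
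\]
By homogeneity $N_{p,b}(S(h))=N_{p,a}(S(ah/b))$. Using the upper bound for all $u$ and the lower bound for $u_t=th$, we find
\[
\Lambda\Big(\frac{ar}{a+\theta}\Big)-C_\theta\varepsilon r^q\le m_f(r)^q\le\Lambda\Big(\frac{ar}{a-\theta}\Big)+C_\theta\varepsilon r^q .
\]
Divide by $r^q$ and let $r\to\infty$, then $\varepsilon\to0$, then $\theta\to0$. This gives $\kappa_f=\kappa$.

Finally we check that $\kappa_f<\infty$ implies $\kappa<\infty$. Let $h\in H$, $r=|h|_H$ and $k=n_a(h)$. Since $\max_\pm|h_J\pm x_J|\ge|h_J|$, we have $n_a(h+x)+n_a(h-x)\ge k$ for every $x$. By symmetry, $n_a(W_1+h)\ge k/2$ with probability at least $1/2$. As $f^q\ge n_a(X)$, Theorem \ref{ThIso} gives $\mu(f^q\ge k/2)\ge\Phi(-r)$. By Theorem \ref{ThMain}(i), $k/2\le m_f(r+1)^q$. If $\kappa_f<\infty$ this yields (\ref{weak2}), and so $\kappa<\infty$.
\end{proof}

\begin{remark}\label{RemEx}
Let $\rho\in[3/2,2)$ and $X^i=B^i+\xi_i\varphi$. Here the $B^i$ are fractional Brownian motions with Hurst parameter $1/(2\rho)$ and the $\xi_i$ are standard normal, all independent. The function $\varphi$ is a $1/\rho$-H\"older Weierstrass function with $\varphi(0)=0$ and oscillation at least $c|J|^{1/\rho}$ on every $J$. The covariance has finite $\rho$-variation. Finite $p$-variation of $X$ requires $p\ge2\rho$, and $H\subset C^{q\text{-var}}$ requires $q\ge\rho$. So $1/p+1/q\le1$, and complementary Young regularity fails. Since $n_\delta(\varphi)\ge c'\delta^{-\rho}$ for small $\delta$, Theorem \ref{ThCLL} applies with $q=\rho$ and $0<\kappa<\infty$. In particular the power $2/\rho$ cannot be increased.
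\end{remark}

\begin{remark}
For Brownian motion $\rho=q=1$. We have $\|S(h)\|_{p;J}\le\|h\|_{1;J}$ and $\|h\|_{1;[0,1]}\le|h|_H$, with equality for linear paths. So $\Lambda(r)=\lfloor r/a\rfloor$, and the critical exponent for $N_{p,a}(\X)^2$ is $a^2/2$. For fractional Brownian motion, Boedihardjo, Geng and Wang \cite{BG,BGW} have shown that the power in the estimate of \cite{CLL} is attained even by solutions of differential equations.
\end{remark}

\subsection{Integrability of the Jacobian}

Let $\X$ be as in Section \ref{SecGauss}, and let $V_1,\dots,V_d$ be smooth vector fields which are bounded together with all their derivatives. Denote by $\mathcal J_t$ the derivative, with respect to the initial point, of the solution of $dY=V(Y)\,d\X$. As in \cite{CLL}, split $[0,1]$ into at most $N_{p,1}(\X)+1$ intervals on which the $p$-variation of $\X$ is at most $1$. On each of them the derivative of the flow is bounded by a constant, uniformly in the starting point \cite[Chapter 11]{FV}. The chain rule gives $\sup_t|\mathcal J_t|\le C^{N_{p,1}(\X)+1}$. By Theorem \ref{ThCLL} with $q=\rho$,
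\[
\Ex\exp\Big(\eta\big(\log^+\sup_{t\le1}|\mathcal J_t|\big)^{2/\rho}\Big)<\infty\quad\text{for some }\eta>0 .
\]
Since $2/\rho>1$, the Jacobian has moments of all orders throughout the range $\rho<2$.

\end{document}
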